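\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\LExt}{\mathsf{LExt}}
\newcommand{\nmExt}{\mathsf{nmExt}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Maj}{\mathsf{Maj}}
\newcommand{\SROLBP}{\mathsf{SROLBP}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\polylog}{\mathsf{polylog}}
\newcommand{\algrule}{\par\noindent\hrulefill\par}

\title{Directional and Non-Malleable Affine Extractors for\\
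Polylogarithmic Entropy with Negligible Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Directional affine extractors were introduced by Gryaznov, Pudl\'ak, and Talebanfard
(CCC '22) to prove average-case lower bounds for strongly read-once linear branching
programs ($\SROLBP$s). Li and Zhong (CCC '24) constructed them with negligible error for
entropy roughly $n/\log\log n$, and recently lowered this to $O(n/\log n)$. To our
knowledge, negligible error was not known for any smaller entropy, even for ordinary
affine extractors over $\F_2$.

We bring the entropy requirement down to polylogarithmic. Our results are:
\begin{itemize}
\item For every $k\ge\log^C n$, an explicit directional affine extractor for entropy $k$
with error $2^{-k^{\Omega(1)}}$ and output length $(1/2-o(1))k$.
\item More generally, an explicit affine extractor with $m$ output bits and error $\eps$
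that is non-malleable against $h\ge0$ affine tamperings, for entropy
$(h+1)m+\poly(h,\log(n/\eps))$.
\item An explicit function that has correlation $O(\eps)$ with $\SROLBP$s of size up to
$2^{n-\polylog(n/\eps)}$.
\end{itemize}
The construction computes a seed from the source itself, by a lightest bin protocol whose
outcome has low probabilistic degree over $\F_2$. The recent correlation bounds of
Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola then let us use this seed as though it
were independent of the source.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A deterministic extractor turns every distribution from some structured class into nearly
uniform bits. One of the most studied classes consists of the uniform distributions on
affine subspaces. Extractors for this class are also a standard supply of hard functions,
since many weak models of computation become trivial on a large subspace.

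\begin{definition}[Affine extractor]
An \emph{affine source} of entropy $k$ is a uniformly random point of a $k$-dimensional
affine subspace of $\F_2^n$. A function $F:\F_2^n\to\F_2^m$ is an \emph{affine extractor}
for entropy $k$ with error $\eps$ if $F(X)\approx_\eps U_m$ whenever $X$ is an affine
source of entropy at least $k$. Here $U_m$ is uniform on $\F_2^m$, and $\approx_\eps$
denotes statistical distance at most $\eps$.
\end{definition}

Lower bounds for branching programs need more than this. Gryaznov, Pudl\'ak, and
Talebanfard~\cite{GPT22} asked that the output stay random given the output on a translate
of the source. This is a special case of the affine non-malleability of Chattopadhyay and
Li~\cite{CL17}, which we state for several tamperings as in~\cite{LZ26}.

\begin{definition}[Directional and non-malleable affine extractors]\label{def:nm}
A \emph{$(k,h)$-tampered source} is a tuple $(X_0,\dots,X_h)$ in which $X_0$ is an affine
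source of entropy at least $k$, and each $X_j$ with $j\ge1$ equals $T_j(X_0)$ for an affine
map $T_j:\F_2^n\to\F_2^n$ that has no fixed point in the support of $X_0$. A function
$F:\F_2^n\to\F_2^m$ is an \emph{$h$-non-malleable affine extractor} for entropy $k$ with
error $\eps$ if every such tuple satisfies
\[
(F(X_0),F(X_1),\dots,F(X_h))\approx_\eps(U_m,F(X_1),\dots,F(X_h)).
\]
It is a \emph{directional affine extractor} if this holds for $h=1$ and all translations
$T_1(x)=x+a$ with $a\neq0$.
\end{definition}

The model for which directional extractors were designed is the following.

\begin{definition}[Strongly read-once linear branching program~\cite{GPT22}]
A \emph{linear branching program} is a branching program whose inner nodes query linear
forms on $\F_2^n$. Its size is the number of inner nodes. It is \emph{strongly read-once}
if, for every inner node $v$, the span of the forms queried on paths leading to $v$ meets
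the span of the forms queried at or after $v$ only in $0$. We write $\SROLBP_\eps(f)$ for
the least size of such a program that agrees with $f$ on at least a $1/2+\eps$ fraction of
the inputs.
\end{definition}

Known constructions of affine extractors achieve either small entropy or small error. On
the side of small entropy, Li~\cite{Li16} handled entropy $\polylog(n)$ with error
$n^{-\Omega(1)}$. For constant error, Chattopadhyay, Goodman, and Liao~\cite{CGL21} and then
Li~\cite{Li23} reduced the entropy to $O(\log n)$. Li and Zhong~\cite{LZ24b} obtained
non-malleable extractors in both regimes. These constructions end with a resilient function,
as in the work of Chattopadhyay and Zuckerman~\cite{CZ19}. Some input of such a function
always has inverse-polynomial influence~\cite{KKL88}, so this method does not give error
$n^{-\omega(1)}$.

On the side of small error, Bourgain~\cite{Bou07} handled every constant entropy rate with
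error $2^{-\Omega(n)}$. Yehudayoff~\cite{Yeh11} and Li~\cite{Li11} reached entropy about
$n/\sqrt{\log\log n}$. The first directional extractor~\cite{GPT22} needed entropy above
$2n/3$. The starting point of this paper is the work of Li and Zhong~\cite{LZ24a}, which
gives directional extractors with error $2^{-n^{\Omega(1)}}$ for entropy
$O(n(\log\log\log n)^2/\log\log n)$. The same authors recently improved the entropy to
$O(n/\log n)$, for any constant number of affine tamperings~\cite{LZ26}. As far as we know,
this is the smallest entropy at which any explicit affine extractor over $\F_2$ has had
negligible error.

The lower bounds for $\SROLBP$s show the same split. The extractors of~\cite{LZ26} give size
$2^{n-O(n/\log n)}$ with negligible correlation. Chattopadhyay and Liao~\cite{CL23} prove size
$2^{n-\polylog(n)}$, but only with correlation $n^{-\Omega(1)}$.

\subsection{Our Results}

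We obtain small entropy and small error together. Throughout, \emph{explicit} means that one
deterministic algorithm, given the parameters and the input, evaluates the function in time
$\poly(n)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\ge2$, $h\ge0$ and
$m\ge1$ be integers, let $0<\eps\le1/2$, and suppose that
\[
n\ \ge\ k\ \ge\ (h+1)m+\big((h+1)\log(n/\eps)\big)^{C}.
\]
Then there is an explicit $h$-non-malleable affine extractor $\nmExt:\F_2^n\to\F_2^m$ for
entropy $k$ with error $\eps$.
\end{theorem}

The cases $h=1$ and $h=0$ give the following.

\begin{corollary}\label{cor:dir}
There is a constant $C'$ such that, for all $n\ge16$ and $\log^{C'}n\le k\le n$, there is an
explicit directional affine extractor for entropy $k$ with error $2^{-k^{1/C'}}$ and output
length $\lfloor(k-\sqrt k)/2\rfloor$. There is also an explicit affine extractor with the
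same entropy and error and with output length $\lfloor k-\sqrt k\rfloor$.
\end{corollary}

In particular, error $2^{-n^{\Omega(1)}}$ is attainable at entropy $n^\gamma$ for every
constant $\gamma>0$. The term $(h+1)m$ in Theorem~\ref{thm:main} is necessary
(Remark~\ref{rem:opt}). Table~\ref{tab} compares the constructions.

\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\toprule
Reference & Tampering & Entropy $k$ & Error & Output\\
\midrule
\cite{LZ24a} & one translation & $\delta n$ & $2^{-\Omega(n)}$ & $\Omega(n)$\\
\cite{LZ24a} & one translation & $O\big(\frac{n(\log\log\log n)^2}{\log\log n}\big)$ & $2^{-n^{\Omega(1)}}$ & $n^{\Omega(1)}$\\
\cite{LZ24b} & one affine map & $\ge\polylog(n)$ & $n^{-\Omega(1)}$ & $k^{\Omega(1)}$\\
\cite{LZ26} & $O(1)$ affine maps & $\delta n$ & $2^{-\Omega(n)}$ & $\Omega(n)$\\
\cite{LZ26} & $O(1)$ affine maps & $O(n/\log n)$ & $2^{-n^{1-\delta}}$ & $n^{1-\delta}$\\
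Theorem~\ref{thm:main} & $h\le k^{\Omega(1)}$ affine maps & $\ge\polylog(n)$ & $2^{-k^{\Omega(1)}}$ & $(1-o(1))\frac{k}{h+1}$\\
\bottomrule
\end{tabular}
\caption{Explicit directional and non-malleable affine extractors. Here $0<\delta<1$ is any constant.}
\label{tab}
\end{table}

For branching programs we get nearly maximal size and negligible correlation at once.

\begin{theorem}\label{thm:bp}
There is a constant $C''$ such that, whenever $n\ge2$, $0<\eps\le1/2$ and
$\log^{C''}(n/\eps)\le n$, there is an explicit $f:\F_2^n\to\F_2$ with
\[
\SROLBP_\eps(f)\ \ge\ 2^{\,n-\log^{C''}(n/\eps)}.
\]
\end{theorem}

The constant $C$ is large, and we have not tried to optimize it. For this reason we do not
improve the error bounds $2^{-\Omega(n)}$ and $2^{-n^{1-\delta}}$ that~\cite{LZ24a,LZ26}
obtain for sources of very high entropy.

\subsection{Overview of the Techniques}

We first describe the case without tampering. In this overview, ``short'' and ``low'' mean
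at most $\poly(\log(n/\eps))$.

\paragraph{Using a seed that depends on the source.}
Let $\LExt$ be a linear seeded extractor. For almost every fixed seed $s$, the string
$\LExt(X,s)$ is exactly uniform. Suppose we can compute from $X$ a short seed $\sigma(X)$
that is such a good seed with probability $1-\eps$. This does not make
$\LExt(X,\sigma(X))$ uniform, because conditioning on $\sigma(X)=s$ destroys the affine
structure of $X$.

Suppose, however, that $\sigma$ is a polynomial map of low degree. The indicator of
$\sigma(X)=s$ is then an average of low-degree phases $(-1)^{P(X)}$. We output
$\Phi(\LExt(X,\sigma(X)))$, where $\Phi$ has tiny correlation with all low-degree
polynomials. Each good seed contributes at most this correlation to the bias, and we can
afford to sum over all seeds. The same argument works if $\sigma$ only agrees with a
low-degree map with probability $1-\eps$.

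The degree here is larger than $\log n$, and until recently no suitable $\Phi$ was known in
that range. Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola~\cite{CHLLTV26} have now shown
that the XOR of majorities works, and our result relies on their theorem. Correlation bounds
for polynomials were used to build affine extractors in~\cite{Li11,LZ24a}, through a
hierarchy of degrees with one level for each block of the source. We use the bound once. A
related use of hard functions, to decouple random bits from the input they were computed
from, appears in typically-correct derandomization~\cite{KvMS12}.

\paragraph{Generating the seed.}
As in~\cite{CZ19,Li16}, we turn $X$ into a table with $N=\poly(n)$ rows. At least half of
the rows are good, and a correlation breaker makes every good row almost independent of any
short list of other rows. Each entry depends on few linear forms in $X$, so it has low
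degree.

We then use a version of Feige's lightest bin protocol~\cite{Fei99}, which Li~\cite{Li13}
brought into extractor constructions. Every row picks one of $N/B$ bins, where $B$ is small.
The first bin with at most $B$ members becomes the committee, and $\sigma$ is the XOR of one
string from each member. Except with probability $O(\eps)$, every bin contains a good row,
and hence so does the committee. The bad rows may influence which committee is chosen. But
there are only about $N^B$ committees, so a union bound shows that $\sigma$ avoids every
sufficiently sparse set of seeds.

Thus $\sigma$ is a condenser with negligible error; see~\cite{BCDT19,DF25} for earlier
low-error condensers. The extra property we need is low degree. The event that a bin has
more than $B$ members is an OR of low-degree polynomials, and the choice of the first light
bin adds one AND. So the Razborov--Smolensky approximation applies to $\sigma$.

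\paragraph{Non-malleability.}
Each committee member appends a linear hash of $X$ to the advice that it gives the
correlation breaker. With high probability, a good member then has advice that occurs in no
tampered execution. It follows that $\sigma(X_0)$ avoids sparse sets even when they are
chosen as a function of $\sigma(X_1),\dots,\sigma(X_h)$. This lets us fix all the tampered
strings $\LExt(X_j,\sigma(X_j))$ before we apply the correlation bound. Finally, we use the
resulting short output as one more seed, to extract the remaining entropy.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} states the results that we use. Section~\ref{sec:cb} builds the
correlation breaker and Section~\ref{sec:seed} builds the seed generator.
Theorem~\ref{thm:main} and Corollary~\ref{cor:dir} are proved in Section~\ref{sec:ext}, and
Theorem~\ref{thm:bp} in Section~\ref{sec:bp}. Section~\ref{sec:open} lists open problems.

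\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. The constants hidden in $O(\cdot)$ are absolute. We say that
$A\in\F_2^m$ is \emph{$\eps$-close to uniform given $B$} if $(A,B)\approx_\eps(U_m,B)$, where
$U_m$ is independent of $B$.

\subsection{Entropy and Seeded Extractors}

The min-entropy of $X$ is $H_\infty(X)=-\log\max_x\Pr[X=x]$. We use the following standard
fact.

\begin{lemma}\label{lem:chain}
If $W$ takes at most $2^z$ values, then with probability at least $1-\eps$ over $w\sim W$ we
have $H_\infty(X\mid W=w)\ge H_\infty(X)-z-\log(1/\eps)$.
\end{lemma}

A function $\Ext:\F_2^n\times\F_2^d\to\F_2^m$ is a \emph{strong linear $(k,\eps)$-extractor}
if $\Ext(\cdot,s)$ is linear for every $s$, and $\Ext(X,S)$ is $\eps$-close to uniform given
$S$ whenever $H_\infty(X)\ge k$ and $S$ is uniform and independent of $X$. We need two
settings of the parameters of Trevisan's extractor. A seed can always be padded with unused
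bits.

\begin{theorem}[\cite{Tre01,RRV02}]\label{thm:lext}
There is a constant $c_0\ge1$ for which the following explicit extractors exist.
\begin{enumerate}
\item If $0<\eps\le1/2$, $d\ge c_0\log^3(n/\eps)$ and $m+d\le n$, a strong linear
$(m+d,\eps)$-extractor $\F_2^n\times\F_2^d\to\F_2^m$.
\item If $r\ge c_0$, $r^2\le n\le r^4$ and $d\ge c_0\log n$, a strong linear
$(r^2,1/10)$-extractor $\F_2^n\times\F_2^d\to\F_2^r$.
\end{enumerate}
\end{theorem}

\subsection{Affine Sources}

Random variables are \emph{jointly affine} if they are affine functions of one random vector
$\Omega$ that is uniform on a translate of a linear subspace $V$. We write $\hat Y$ for the
linear part of such a variable $Y$. Then $Y$ is uniform on a translate of $\hat Y(V)$, and
its entropy is $H(Y)=\dim\hat Y(V)$. The next lemma is elementary linear algebra.

\begin{lemma}[Affine conditioning]\label{lem:cond}
Let $Y$ and $Z\in\F_2^z$ be jointly affine. Conditioned on any value of $Z$, the vector
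$\Omega$ is uniform on a translate of $V\cap\ker\hat Z$, and $Y$ is uniform on a translate of
$\hat Y(V\cap\ker\hat Z)$. The latter subspace does not depend on the value of $Z$, and its
dimension is at least $H(Y)-z$.
\end{lemma}

\begin{lemma}[\cite{Rao09}]\label{lem:onto}
Let $\Ext:\F_2^n\times\F_2^d\to\F_2^m$ be a strong linear $(k,\eps)$-extractor, and let $W$
be a subspace of dimension at least $k$. Then $\Ext(W,s)=\F_2^m$ for all but a $2\eps$
fraction of the seeds $s$.
\end{lemma}

\begin{proof}
The uniform distribution on a proper subspace is at distance at least $1/2$ from $U_m$.
\end{proof}

We also use a rank condenser in the style of Gabizon and Raz~\cite{GR08}, in the folded form
of~\cite{FS12,GK16}. Let $q>n$ be a power of $2$ and let $\gamma$ generate $\F_q^*$. View
$x\in\F_2^n$ as a polynomial of degree less than $n$. For $\zeta\in\F_q$, define the
$\F_2$-linear map
\[
G^u_\zeta(x)=\big(x(\zeta),x(\gamma\zeta),\dots,x(\gamma^{u-1}\zeta)\big)\in\F_q^u\cong\F_2^{u\log q}.
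\]

\begin{lemma}\label{lem:gr}
For every subspace $W\subseteq\F_2^n$, all but at most $nu$ elements $\zeta\in\F_q$ satisfy
$\dim_{\F_2}G^u_\zeta(W)\ge\min(u,\dim W)$.
\end{lemma}

\begin{proof}
Let $w=\min(u,\dim W)$. Choose nonzero $v_1,\dots,v_w\in W$ of distinct degrees
$e_1,\dots,e_w$. The polynomial $\det(v_i(\gamma^{j-1}T))_{i,j\le w}$ has degree at most
$\sum_ie_i\le nu$. Its coefficient of $T^{\sum_ie_i}$ is the Vandermonde determinant of the
distinct elements $\gamma^{e_i}$, so the polynomial is nonzero. If $\zeta$ is not a root, the
vectors $G^u_\zeta(v_i)$ are independent over $\F_q$, and hence over $\F_2$.
\end{proof}

\subsection{Polynomials}

All polynomials in the rest of the paper, other than univariate ones, are over $\F_2$. Any
Boolean function of $r$ linear forms is a polynomial of degree at most $r$.

\begin{lemma}[\cite{Raz87,Smo87}]\label{lem:rs}
Let $f$ be the OR or the AND of any number of bits, and let $w\ge1$. There is a random
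polynomial $P$ of degree at most $w$ such that $\Pr_P[P(z)\neq f(z)]\le2^{-w}$ for every $z$.
\end{lemma}

For odd $\ell$, let $\Maj_\ell^{\oplus g}$ be the XOR of the majorities of $g$ disjoint
blocks of $\ell$ bits.

\begin{theorem}[{\cite[Theorem 1]{CHLLTV26}}]\label{thm:corr}
Every polynomial $P:\F_2^{g\ell}\to\F_2$ of degree at most $D$ satisfies
\[
\Big|\E_y\,(-1)^{\Maj_\ell^{\oplus g}(y)+P(y)}\Big|\le\big(4D/\sqrt\ell\big)^g,
\]
where $y$ is uniform.
\end{theorem}

\section{Affine Correlation Breaker}\label{sec:cb}

Correlation breakers originate in~\cite{Coh15,CGL16}, and versions for affine sources appear
in~\cite{Li16,CGL21}. We need one that reads a single short string and tolerates many
tamperings. Polynomial losses do not matter for us, so we give a simple construction with a
full proof. It combines look-ahead extraction~\cite{DW09}, Cohen's flip-flop
idea~\cite{Coh15}, and the cover-free families of Kautz and Singleton~\cite{KS64}.

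\begin{theorem}\label{thm:cb}
There is a constant $c_1\ge1$ with the following property. Let $t,b,m\ge1$, $r\ge2$ and
$0<\eps\le1/2$ satisfy $r\ge(tbm\log(r/\eps))^{c_1}$. Then there is a function
$\CB:\F_2^r\times\F_2^b\to\F_2^m$, computable in time $\poly(r)$, such that the following
holds. Let $Y^0,\dots,Y^t\in\F_2^r$ be jointly affine with $Y^0$ uniform, and let
$\alpha^0,\dots,\alpha^t\in\F_2^b$ be fixed strings with
$\alpha^0\notin\{\alpha^1,\dots,\alpha^t\}$. Then $\CB(Y^0,\alpha^0)$ is $\eps$-close to
uniform given $(\CB(Y^j,\alpha^j))_{j=1}^t$.
\end{theorem}

The conclusion for fewer than $t$ tamperings follows by adding dummy ones.

\subsection{Look-Ahead Extraction}

Let $\Ext:\F_2^r\times\F_2^d\to\F_2^d$ be a strong linear $(2d,\delta)$-extractor. Its
\emph{look-ahead sequence} on $y\in\F_2^r$ is defined by letting $R_1(y)$ be the first $d$
bits of $y$ and setting $R_{i+1}(y)=\Ext(y,R_i(y))$.

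\begin{lemma}\label{lem:la}
Let $Y^0,\dots,Y^p\in\F_2^r$ be jointly affine, with
$H(Y^0)\ge r-\Delta\ge(p+1)Ld+2d$. Let $\Theta_i$ be the transcript consisting of all
$R_{i'}(Y^j)$ with $i'\le i$ and $0\le j\le p$.
\begin{enumerate}
\item Every event $\Theta_i=\theta$ is defined by $(p+1)id$ affine equations in $\Omega$.
\item Let $2\le i\le L$, or let $i=1$ and $\Delta=0$. Except with probability
$2^{\Delta+1}L\delta$ over $\theta\sim\Theta_{i-1}$, the string $R_i(Y^0)$ is exactly uniform
conditioned on $\Theta_{i-1}=\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value $\theta$ specifies every seed used in the first $i$ rounds, and $\Ext$ is linear
for a fixed seed. This proves the first item. It also shows that the strings $R_i(Y^j)$ are
affine functions of $\Omega$ once $\Theta_{i-1}$ is fixed.

The string $R_1(Y^0)$ has entropy at least $d-\Delta$. Now let $i<L$, and fix a value
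$\theta$ of $\Theta_{i-1}$ conditioned on which $R_i(Y^0)$ has entropy at least $d-\Delta$.
Condition further on any value of $(R_i(Y^j))_j$. By Lemma~\ref{lem:cond}, $Y^0$ becomes
uniform on a translate of a subspace $W_\theta$ that depends only on $\theta$, and
\[
\dim W_\theta\ge r-\Delta-(p+1)id\ge2d.
\]
By Lemma~\ref{lem:onto}, at most a $2\delta$ fraction of the seeds fail to map $W_\theta$
onto $\F_2^d$. Given $\theta$, the string $R_i(Y^0)$ is such a seed with probability at most
$2^{\Delta+1}\delta$. When it is not, $R_{i+1}(Y^0)$ is uniform conditioned on $\Theta_i$.
Induction and a union bound over the rounds give the second item.
\end{proof}

\subsection{The Construction}

\begin{algorithm}[H]
\caption{$\CB(y,\alpha)$}\label{alg:cb}
\textbf{Input:} $y\in\F_2^r$ and advice $\alpha\in\F_2^b$.\qquad
\textbf{Output:} a string in $\F_2^m$.
\algrule
\textbf{Sub-Routines and Parameters:}
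Let $q_0$ be the least power of $2$ greater than $tb$. Let $L=q_0^2$, and identify
$\{1,\dots,L\}$ with $\F_{q_0}^2$. Set
\begin{align*}
\delta&=\frac{\eps}{8L}, & d&=\lceil c_0\log^3(r/\delta)\rceil, & \Delta&=(t+1)Ld,\\
\delta'&=\frac{\eps\,2^{-\Delta}}{4(L+1)}, & d'&=\max\{m,\lceil c_0\log^3(r/\delta')\rceil\}, &
r'&=\Delta+(t+1)L(L+1)d'+2d'.
\end{align*}
The following extractors come from Theorem~\ref{thm:lext}(1).
\begin{itemize}
\item $R_i$ is the look-ahead sequence on $\F_2^r$ with seed length $d$ and error $\delta$.
\item $R'_i$ is the look-ahead sequence on $\F_2^{r'}$ with seed length $d'$ and error $\delta'$.
\item $\Ext^*:\F_2^r\times\F_2^d\to\F_2^{r'}$ is a strong linear $(r'+d,\delta)$-extractor.
\end{itemize}
\algrule
\begin{enumerate}
\item For $1\le i\le L$, let $Q_i(y)=\Ext^*(y,R_i(y))$.
\item For $1\le i\le L$, let $\psi_i(y)$ be the first $m$ bits of $R'_{L+2-i}(Q_i(y))$.
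\item View $\alpha$ as a polynomial of degree less than $b$, and let
$S_\alpha=\{(z,\alpha(z)):z\in\F_{q_0}\}$.
\item Output $\bigoplus_{i\in S_\alpha}\psi_i(y)$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:cb}]
Each of $L,d,\Delta,d',r'$ is at most $(tbm\log(r/\eps))^{O(1)}$. So for a large enough $c_1$
we have
\begin{equation}\label{eq:r}
r\ge\big((t+1)L+2\big)r'.
\end{equation}
Since $r'\ge\Delta\ge d$, this implies $r\ge(t+1)Ld+2d$ and $r\ge r'+d$. Hence the three
extractors exist.

\begin{claim}\label{clm:tag}
For every $1\le\tau\le L$, the string $\psi_\tau(Y^0)$ is $\eps$-close to uniform given all
$\psi_i(Y^j)$ with $i\neq\tau$ and $0\le j\le t$.
\end{claim}

\begin{proof}
We first deal with the indices $i<\tau$. Let $\Theta_i$ be the transcript of the sequence
$R$ on $Y^0,\dots,Y^t$. By Lemma~\ref{lem:la}, except with probability $2L\delta$ over
$\theta\sim\Theta_{\tau-1}$, the seed $R_\tau(Y^0)$ is uniform conditioned on $\theta$. Fix
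such a $\theta$. It specifies the values $s_{i,j}$ of $R_i(Y^j)$ for $i<\tau$. Consider
\[
Z_\theta=\big(\Ext^*(Y^j,s_{i,j})\big)_{i<\tau,\ 0\le j\le t}
\]
as an affine function on the original, unconditioned space. It has at most $(t+1)Lr'$ bits.
By Lemma~\ref{lem:cond} and~\eqref{eq:r}, conditioning on $Z_\theta$ alone makes $Y^0$
uniform on a translate of a subspace $W_\theta$ of dimension at least $r'+d$. This subspace
depends only on $\theta$. By Lemma~\ref{lem:onto}, except with probability $2\delta$, the
value $s$ of $R_\tau(Y^0)$ satisfies $\Ext^*(W_\theta,s)=\F_2^{r'}$. Fix such an $s$. The
exceptions so far have total probability at most $2L\delta+2\delta\le\eps/2$.

Now condition on any value of $(\Theta_L,Z_\theta)$ that is consistent with $\theta$ and
$s$. Conditioned on $Z_\theta$ alone, $\Ext^*(Y^0,s)$ is uniform. Conditioning on $\Theta_L$
adds $\Delta$ affine equations, by Lemma~\ref{lem:la}(1). Therefore, under this
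conditioning:
\begin{itemize}
\item all the strings $Q_i(Y^j)$ are jointly affine;
\item $Q_\tau(Y^0)=\Ext^*(Y^0,s)$ has entropy at least $r'-\Delta$;
\item for $i<\tau$, the strings $Q_i(Y^j)$, and hence $\psi_i(Y^j)$, are constants.
\end{itemize}

It remains to deal with $i>\tau$. Apply Lemma~\ref{lem:la} to the sequence $R'$ with $L+1$
rounds. Take $Q_\tau(Y^0)$ as the first string, and the $Q_i(Y^j)$ with $i>\tau$ as the
others. There are at most $(t+1)L$ strings in total, so the entropy hypothesis holds by the
choice of $r'$. Note that $2\le L+2-\tau\le L+1$. Except with probability
$2^{\Delta+1}(L+1)\delta'=\eps/2$, the string $R'_{L+2-\tau}(Q_\tau(Y^0))$ is uniform
conditioned on the transcript of the earlier rounds. That transcript determines $\psi_i(Y^j)$
for every $i>\tau$, because $L+2-i<L+2-\tau$.
\end{proof}

Distinct polynomials of degree less than $b$ agree on fewer than $b$ points, and $q_0>tb$.
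So some $\tau\in S_{\alpha^0}$ lies in none of $S_{\alpha^1},\dots,S_{\alpha^t}$. The string
$\CB(Y^0,\alpha^0)\oplus\psi_\tau(Y^0)$ and the strings $\CB(Y^j,\alpha^j)$ with $j\ge1$ are
then functions of the $\psi_i(Y^j)$ with $i\neq\tau$. The theorem follows from
Claim~\ref{clm:tag}.
\end{proof}

\section{Seed Generator of Low Probabilistic Degree}\label{sec:seed}

This section proves the following theorem. Its first item says that $\sigma$ avoids sparse
sets, even in the presence of tampering. Its second item says that $\sigma$ is close to a
polynomial map of low degree.

\begin{theorem}\label{thm:seed}
Let $n\ge2$, $h\ge0$ and $0<\eta\le1/2$. There are $0<\delta\le1/2$ and integers $d,D,k_1$
with
\[
d\ge c_0\log^3(n/\delta)\qquad\text{and}\qquad d,D,k_1\le\big((h+1)\log(n/\eta)\big)^{O(1)}
\]
such that, if $k_1\le n$, there is an explicit $\sigma:\F_2^n\to\F_2^d$ with the following
properties.
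\begin{enumerate}
\item For all $s_1,\dots,s_h\in\F_2^d$, let $\mathcal B(s_1,\dots,s_h)\subseteq\F_2^d$ be a
set of density at most $2\delta$. Then every $(k_1,h)$-tampered source satisfies
\[
\Pr\big[\sigma(X_0)\in\mathcal B(\sigma(X_1),\dots,\sigma(X_h))\big]\le6\eta.
\]
\item There is a random polynomial map $\tilde\sigma:\F_2^n\to\F_2^d$ of degree at most $D$
such that $\Pr_{\tilde\sigma}[\tilde\sigma(x)\ne\sigma(x)]\le\eta/(h+1)$ for every $x$.
\end{enumerate}
\end{theorem}

\subsection{The Construction}

Let $q$ be the least power of $2$ with $q\ge16n^3$, and let $d_0=\lceil2c_0\log n\rceil$. A
\emph{row} is a pair $a=(\zeta,y)\in\F_q\times\F_2^{d_0}$. There are $N=q2^{d_0}=\poly(n)$
rows, and we name them by strings of $\log N$ bits. Let $B$ be the least power of $2$ with
$B\ge2\log(2N/\eta)$. The remaining parameters are defined in this order:
\begin{align*}
t&=4(h+1)B, & u&=\lceil\log((h+1)N/\eta)\rceil,\\
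b&=\log N+u\log q, & K&=2^{(b+1)t},\\
\delta&=\eta/K, & d&=\max\{\log N,\lceil c_0\log^3(n/\delta)\rceil\},\\
r&=\lceil(tbd\log(n/\delta))^{c_1}\rceil, & D&=(u+2)^2(B+1)r,\qquad k_1=r^2.
\end{align*}
The numbers $B,t,u,b,\log K,d,r,D,k_1$ are all at most $((h+1)\log(n/\eta))^{O(1)}$. We
assume from now on that $k_1\le n$. Then $h,B,u,\log q\le b t\le r\le n<N$. Since
$b\ge2\log N$, we also have
\begin{equation}\label{eq:K}
K\ge tN^{t+1}.
\end{equation}

\begin{algorithm}[H]
\caption{$\sigma(x)$}\label{alg:seed}
\textbf{Input:} $x\in\F_2^n$.\qquad\textbf{Output:} a seed in $\F_2^d$.
\algrule
\textbf{Sub-Routines and Parameters:}
\begin{itemize}
\item $\Ext_0:\F_2^{r^2\log q}\times\F_2^{d_0}\to\F_2^r$ is the strong linear
$(r^2,1/10)$-extractor of Theorem~\ref{thm:lext}(2).
\item For a row $a=(\zeta,y)$, define the linear maps $E_a(x)=\Ext_0(G^{r^2}_\zeta(x),y)$
and $H_a(x)=G^u_\zeta(x)$.
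\item $\CB:\F_2^r\times\F_2^b\to\F_2^d$ is the function of Theorem~\ref{thm:cb} for $t$
tamperings and error $\delta$.
\end{itemize}
\algrule
\begin{enumerate}
\item For every row $a$, let $\beta_a(x)$ be the first $\log(N/B)$ bits of
$\CB(E_a(x),(a,0))$. Place $a$ in the bin named $\beta_a(x)$.
\item Let the \emph{committee} $\mathcal C(x)$ be the set of rows in the lexicographically
first bin that has at most $B$ rows.
\item Output $\displaystyle\sigma(x)=\bigoplus_{a\in\mathcal C(x)}\CB\big(E_a(x),(a,H_a(x))\big)$.
\end{enumerate}
\end{algorithm}

The extractor $\Ext_0$ exists because $r\ge c_0$ and $r^2\log q\le\min(r^4,n^2)$. The
function $\CB$ exists because $r\le n$. There are $N$ rows and $N/B$ bins, so some bin has at
most $B$ rows. The algorithm runs in time $\poly(n)$, including an exhaustive search for the
generator of $\F_q^*$.

\subsection{The Seed Avoids Sparse Sets}

Fix a $(k_1,h)$-tampered source $(X_0,\dots,X_h)$. Call a row $a$ \emph{good} if $E_a(X_0)$
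is uniform and $\Pr[H_a(X_0)=H_a(X_j)]\le2^{-u}$ for every $1\le j\le h$. The set of good
rows depends on the distribution of the source and not on its outcome.

\begin{lemma}\label{lem:good}
At least $N/2$ rows are good.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gr}, $G^{r^2}_\zeta(X_0)$ has entropy at least $r^2$ for all but
$nr^2\le n^2$ values of $\zeta$. For each such $\zeta$, Lemma~\ref{lem:onto} shows that
$E_{(\zeta,y)}(X_0)$ is uniform for at least $4/5$ of the strings $y$.

Fix $j\ge1$. The difference $X_0+X_j$ is uniform on an affine subspace $v+W$ that does not
contain $0$. If $\dim W\ge u$, apply Lemma~\ref{lem:gr} to $W$. For all but $nu$ values of
$\zeta$, the variable $G^u_\zeta(X_0+X_j)$ has entropy at least $u$, so it is zero with
probability at most $2^{-u}$. If $\dim W<u$, apply the lemma to the span of $W$ and $v$. For
all but $nu$ values of $\zeta$, the map $G^u_\zeta$ is injective on this span, so
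$G^u_\zeta(X_0+X_j)$ is never zero.

In all we have excluded at most $n^2+hnu\le2n^3\le q/8$ values of $\zeta$. The fraction of
good rows is therefore at least $\frac78\cdot\frac45>\frac12$.
\end{proof}

\begin{lemma}\label{lem:bins}
With probability at least $1-2\eta$, on input $X_0$ every bin contains a good row.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be a set of exactly $N/2$ good rows. Fix a bin $c$, and let $p=B/N$. Distinct
rows have distinct advice in Step 1. By Theorem~\ref{thm:cb} and a hybrid argument, the
strings $(\beta_a(X_0))_{a\in J}$ are jointly $t\delta$-close to uniform for every
$J\subseteq\mathcal G$ with $|J|\le t$. So the probability that all rows of $J$ choose $c$ is
within $t\delta$ of $p^{|J|}$. There are at most $N^t$ such sets $J$. As $t$ is even, the
Bonferroni inequality gives
\[
\Pr[\text{no row of $\mathcal G$ chooses $c$}]\le\sum_{i=0}^t(-1)^i\binom{N/2}{i}p^i+tN^t\delta.
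\]
The Bonferroni inequality of order $t+1$, applied to $N/2$ independent events of probability
$p$, bounds the sum by
\[
(1-p)^{N/2}+\binom{N/2}{t+1}p^{t+1}\le e^{-B/2}+\Big(\frac{eB}{2(t+1)}\Big)^{t+1}\le2\cdot2^{-B/2}.
\]
The last step uses $t\ge4B$. Take a union bound over the at most $N$ bins. By the choice of
$B$ and by~\eqref{eq:K}, the total is at most $2N2^{-B/2}+tN^{t+1}\delta\le2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}(1)]
A \emph{record} is a set $\rho$ of at most $B$ advice strings $(a,z)\in\F_2^b$. Each record
defines a function
\[
\sigma_\rho(x)=\bigoplus_{(a,z)\in\rho}\CB(E_a(x),(a,z)).
\]
The record of an input $x$ is $\rho(x)=\{(a,H_a(x)):a\in\mathcal C(x)\}$, and we have
$\sigma(x)=\sigma_{\rho(x)}(x)$. The number of tuples $(\rho_0,\dots,\rho_h)$ of records is
at most $(2^b+1)^{B(h+1)}\le K$. Call a tuple \emph{separated} if $\rho_0$ has an element
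$(a,z)$ such that $a$ is good and $(a,z)\notin\rho_1\cup\dots\cup\rho_h$.

The tuple $(\rho(X_0),\dots,\rho(X_h))$ is separated with probability at least $1-3\eta$.
Indeed, by Lemma~\ref{lem:bins}, the committee $\mathcal C(X_0)$ contains a good row except
with probability $2\eta$. Also, except with probability $Nh2^{-u}\le\eta$, every good row $a$
satisfies $H_a(X_0)\neq H_a(X_j)$ for all $j\ge1$.

Now fix a separated tuple $(\rho_0,\dots,\rho_h)$ with witness $(a,z)$. We do not condition
on this being the tuple that actually occurs. The sums
$\sigma_{\rho_0}(X_0),\dots,\sigma_{\rho_h}(X_h)$ have at most $(h+1)B\le t$ terms in total.
One term is $\CB(E_a(X_0),(a,z))$, where $E_a(X_0)$ is uniform. Every other term applies
$\CB$ to an affine function of $X_0$, with fixed advice different from $(a,z)$. By
Theorem~\ref{thm:cb}, $\sigma_{\rho_0}(X_0)$ is $\delta$-close to uniform given
$\sigma_{\rho_1}(X_1),\dots,\sigma_{\rho_h}(X_h)$. Hence
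\begin{equation}\label{eq:fixed}
\Pr\big[\sigma_{\rho_0}(X_0)\in\mathcal B(\sigma_{\rho_1}(X_1),\dots,\sigma_{\rho_h}(X_h))\big]\le2\delta+\delta.
\end{equation}
If the event in the theorem occurs, then either the actual tuple of records is not separated,
or the event in~\eqref{eq:fixed} occurs for some separated tuple. So its probability is at
most $3\eta+3K\delta=6\eta$.
\end{proof}

\subsection{The Seed Has Low Probabilistic Degree}

\begin{proof}[Proof of Theorem~\ref{thm:seed}(2)]
Let $I_{a,c}(x)$ indicate that $\beta_a(x)=c$. It is a function of $E_a(x)$, so its degree is
at most $r$. The indicator that bin $c$ has more than $B$ rows is
\[
\mathsf{heavy}_c(x)=\bigvee_{|J|=B+1}\ \prod_{a\in J}I_{a,c}(x),
\]
where $J$ ranges over sets of rows. By the definition of the committee,
\begin{equation}\label{eq:sigma}
\sigma(x)=\sum_c\big(1+\mathsf{heavy}_c(x)\big)\Big(\bigwedge_{c'<c}\mathsf{heavy}_{c'}(x)\Big)
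\sum_aI_{a,c}(x)\,\CB\big(E_a(x),(a,H_a(x))\big),
\end{equation}
with arithmetic over $\F_2$. Each term of the inner sum is a function of $(E_a(x),H_a(x))$,
which has at most $2r$ bits. So the inner sum has degree at most $2r$.

Let $w=u+1$. Obtain $\tilde\sigma$ from~\eqref{eq:sigma} by replacing, for each $c$, the OR
in $\mathsf{heavy}_c$ and the AND over $c'<c$ with the random polynomials of
Lemma~\ref{lem:rs}. Each $\mathsf{heavy}_c$ becomes a polynomial of degree at most
$w(B+1)r$. Therefore
\[
\deg\tilde\sigma\le(w+1)w(B+1)r+2r\le D.
\]
Fix $x$. We have $\tilde\sigma(x)=\sigma(x)$ unless one of the at most $2N$ random
polynomials errs on the true input of its gate. This has probability at most
$2N2^{-w}\le\eta/(h+1)$.
\end{proof}

\section{Non-Malleable and Directional Affine Extractors}\label{sec:ext}

\subsection{Extracting a Short String}

We first build an extractor with a short output, and state its guarantee in terms of bias.

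\begin{theorem}\label{thm:short}
Let $n\ge2$, $h\ge0$, $m\ge1$ and $0<\xi\le1/2$. There is an integer
$k_0\le((h+1)m\log(n/\xi))^{O(1)}$ such that, if $k_0\le n$, there is an explicit
$F:\F_2^n\to\F_2^m$ with the following property. For every $(k_0,h)$-tampered source and all
$\lambda_0,\dots,\lambda_h\in\F_2^m$ with $\lambda_0\neq0$,
\[
\Big|\E\,(-1)^{\sum_{j=0}^h\langle\lambda_j,F(X_j)\rangle}\Big|\le\xi.
\]
\end{theorem}

\begin{algorithm}[H]
\caption{$F(x)$}\label{alg:short}
\textbf{Input:} $x\in\F_2^n$.\qquad\textbf{Output:} a string in $\F_2^m$.
\algrule
\textbf{Sub-Routines and Parameters:}
Let $\eta=\xi/15$, and take $\sigma,\delta,d,D,k_1$ from Theorem~\ref{thm:seed}. Set
\[
\ell=64D^2+1,\qquad g=(h+1)d+\lceil\log(1/\eta)\rceil,\qquad n_1=mg\ell,\qquad
k_0=\max\{k_1,(h+1)n_1+d\}.
\]
\begin{itemize}
\item $\LExt:\F_2^n\times\F_2^d\to\F_2^{n_1}$ is the strong linear $(n_1+d,\delta)$-extractor
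of Theorem~\ref{thm:lext}(1).
\item $\Phi:\F_2^{n_1}\to\F_2^m$ splits its input into $m$ parts of $g\ell$ bits and applies
$\Maj_\ell^{\oplus g}$ to each part.
\end{itemize}
\algrule
Output $F(x)=\Phi\big(\LExt(x,\sigma(x))\big)$.
\end{algorithm}

\begin{proof}
The bounds on $k_0$ and on the running time follow from Theorem~\ref{thm:seed}. Fix the
source and $\lambda_0,\dots,\lambda_h$. For $\vec s=(s_0,\dots,s_h)\in(\F_2^d)^{h+1}$, put
\[
\chi_{\vec s}=(-1)^{\sum_{j=0}^h\langle\lambda_j,\Phi(\LExt(X_j,s_j))\rangle}.
\]
We must bound $|\E\,\chi_\Sigma|$, where $\Sigma=(\sigma(X_0),\dots,\sigma(X_h))$.

For fixed $s_1,\dots,s_h$, the string $Z=(\LExt(X_j,s_j))_{j=1}^h$ is an affine function of
$X_0$ with $hn_1$ bits. By Lemma~\ref{lem:cond}, conditioning on $Z$ makes $X_0$ uniform on a
translate of a subspace $W=W(s_1,\dots,s_h)$ of dimension at least $k_0-hn_1\ge n_1+d$. Call
$\vec s$ \emph{regular} if $\LExt(W,s_0)=\F_2^{n_1}$. By Lemma~\ref{lem:onto}, for all
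$s_1,\dots,s_h$, at most a $2\delta$ fraction of the seeds $s_0$ make $\vec s$ irregular. So
Theorem~\ref{thm:seed}(1) gives
\begin{equation}\label{eq:reg}
\Pr[\Sigma\text{ is irregular}]\le6\eta.
\end{equation}

\begin{claim}\label{clm:corr}
If $\vec s$ is regular and $P:\F_2^n\to\F_2$ has degree at most $D$, then
$\big|\E\,\chi_{\vec s}\,(-1)^{P(X_0)}\big|\le2^{-g}$.
\end{claim}

\begin{proof}
Condition on any value of $Z$. This fixes the terms with $j\ge1$ in the exponent of
$\chi_{\vec s}$, and $X_0$ becomes uniform on a translate of $W$. Write $W=W'\oplus W''$,
where $W''$ is the kernel of $\LExt(\cdot,s_0)$ on $W$. Condition further on the coset of
$W'$ that contains $X_0$. By regularity, $\LExt(\cdot,s_0)$ is an affine bijection from this
coset to $\F_2^{n_1}$. Hence $y=\LExt(X_0,s_0)$ is uniform, and $P(X_0)$ is a polynomial of
degree at most $D$ in $y$.

Choose a coordinate in which $\lambda_0$ is $1$, and fix the other $m-1$ parts of $y$. Up to
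a sign, the remaining expectation is the correlation of $\Maj_\ell^{\oplus g}$ with a
polynomial of degree at most $D$. By Theorem~\ref{thm:corr}, its absolute value is at most
$(4D/\sqrt\ell)^g\le2^{-g}$.
\end{proof}

By Theorem~\ref{thm:seed}(2) and averaging, we can fix a polynomial map $\tilde\sigma$ of
degree at most $D$ for which $\tilde\Sigma=(\tilde\sigma(X_0),\dots,\tilde\sigma(X_h))$
satisfies $\Pr[\tilde\Sigma\neq\Sigma]\le\eta$. Define
\[
\Gamma=\sum_{\vec s\text{ regular}}\mathbf 1[\tilde\Sigma=\vec s]\;\chi_{\vec s}.
\]
Then $|\Gamma|\le1$ always. Moreover, $\Gamma=\chi_\Sigma$ whenever $\Sigma$ is regular and
$\tilde\Sigma=\Sigma$. By~\eqref{eq:reg},
\[
|\E\,\chi_\Sigma-\E\,\Gamma|\le2(6\eta+\eta)=14\eta.
\]

Each $X_j$ is an affine function of $X_0$, so each bit of $\tilde\Sigma$ has degree at most
$D$ in $X_0$. For a uniformly random $\mu\in\F_2^{(h+1)d}$ we have
\[
\mathbf 1[\tilde\Sigma=\vec s]=\E_\mu\,(-1)^{\langle\mu,\tilde\Sigma+\vec s\rangle}.
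\]
By Claim~\ref{clm:corr}, every term of $\Gamma$ therefore has expectation at most $2^{-g}$ in
absolute value. Summing over $\vec s$ gives $|\E\,\Gamma|\le2^{(h+1)d-g}\le\eta$. We conclude
that $|\E\,\chi_\Sigma|\le15\eta=\xi$.
\end{proof}

\subsection{Extracting the Remaining Entropy}

To lengthen the output, we adapt the technique of Gabizon, Raz, and Shaltiel~\cite{GRS06} and
Shaltiel~\cite{Sha08} to the tampered setting.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=\lceil c_0\log^3(3n/\eps)\rceil$ and $\xi=(\eps/3)2^{-(h+1)d}$. Let $k_0$ be the
entropy bound of Theorem~\ref{thm:short} for output length $d$ and bias $\xi$. Then
$k_0\le((h+1)\log(n/\eps))^{O(1)}$. So, for a large enough $C$, the hypothesis of the theorem
implies
\begin{equation}\label{eq:k}
k\ge(h+1)m+k_0+(h+1)d+\log(3/\eps).
\end{equation}
Let $F:\F_2^n\to\F_2^d$ be the function of Theorem~\ref{thm:short}. Let
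$\Ext:\F_2^n\times\F_2^d\to\F_2^m$ be the strong linear $(m+d,\eps/3)$-extractor of
Theorem~\ref{thm:lext}(1). Define
\[
\nmExt(x)=\Ext(x,F(x)).
\]

Fix a $(k,h)$-tampered source. Write $S_j=F(X_j)$ and $Z_j=\nmExt(X_j)$, and put
$S'=(S_1,\dots,S_h)$ and $Z'=(Z_1,\dots,Z_h)$. Let $S^*\in\F_2^d$ be uniform and independent
of $X_0$. We first show that
\begin{equation}\label{eq:swap}
(S_0,Z_0,S',Z')\approx_{\eps/3}(S^*,\Ext(X_0,S^*),S',Z').
\end{equation}

Fix values $s_0,\dots,s_h$ and $z_0,\dots,z_h$, and write $s'=(s_1,\dots,s_h)$. Let
$\mathcal A$ be the event that $\Ext(X_j,s_j)=z_j$ for all $0\le j\le h$. The two sides
of~\eqref{eq:swap} give these values the probabilities
\[
\Pr[\mathcal A]\cdot\Pr[S_0=s_0,\ S'=s'\mid\mathcal A]
\qquad\text{and}\qquad
\Pr[\mathcal A]\cdot2^{-d}\,\Pr[S'=s'\mid\mathcal A],
\]
both being zero if $\mathcal A$ is empty. The event $\mathcal A$ is defined by $(h+1)m$
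affine equations in $X_0$. So by~\eqref{eq:k}, the source conditioned on a nonempty
$\mathcal A$ is a $(k_0,h)$-tampered source. Expand $\Pr[S_0=s_0,\ S'=s'\mid\mathcal A]$ by
Fourier inversion. The characters with $\lambda_0=0$ contribute exactly
$2^{-d}\,\Pr[S'=s'\mid\mathcal A]$. By Theorem~\ref{thm:short}, the other characters
contribute at most $\xi$ in total. Thus the two probabilities differ by at most
$\xi\,\Pr[\mathcal A]$. For fixed $s_0,\dots,s_h$, the events $\mathcal A$ partition the
probability space. The differences therefore sum to at most $2^{(h+1)d}\xi=\eps/3$, which
proves~\eqref{eq:swap}.

The pair $(S',Z')$ has $h(d+m)$ bits. By Lemma~\ref{lem:chain} and~\eqref{eq:k}, except with
probability $\eps/3$, the source $X_0$ has min-entropy at least $m+d$ conditioned on the
value of this pair. Since $S^*$ is independent of $X_0$, we get
$(\Ext(X_0,S^*),Z')\approx_{2\eps/3}(U_m,Z')$. Together with~\eqref{eq:swap}, this gives
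$(Z_0,Z')\approx_\eps(U_m,Z')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dir}]
Take $C'=4C$ and $\eps=2^{-k^{1/C'}}$. Since $k^{1/C'}\ge\log n\ge4$, we have
\[
(2\log(n/\eps))^C\le(4k^{1/C'})^C\le k^{2C/C'}=\sqrt k.
\]
Apply Theorem~\ref{thm:main} with $h=1$ and with $h=0$. A nonzero translation is an affine
map without fixed points, so the first case gives a directional extractor.
\end{proof}

\begin{remark}\label{rem:opt}
The output length is optimal up to the additive term. Let $X$ be uniform on a
$k$-dimensional linear subspace, and let $a_0,\dots,a_h$ be distinct vectors in it. If $F$ is
$h$-non-malleable with error $\eps$, then each $F(X+a_j)$ is $\eps$-close to uniform given
the others. So these $(h+1)m$ bits are jointly $(h+1)\eps$-close to uniform. They take at
most $2^k$ values, and hence $(h+1)m\le k+1$ whenever $(h+1)\eps\le1/2$.
\end{remark}

\section{Average-Case Hardness for Linear Branching Programs}\label{sec:bp}

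We use the reduction of Gryaznov, Pudl\'ak, and Talebanfard.

\begin{theorem}[\cite{GPT22}]\label{thm:gpt}
Let $f:\F_2^n\to\F_2$ and $0<\beta<1/2$. Suppose that $|\E\,(-1)^{f(X)+f(X+a)}|\le\beta$ for
every affine source $X$ of entropy at least $k$ and every $a\neq0$. Then every $\SROLBP$ of
size at most $\beta2^{n-k-1}$ agrees with $f$ on at most a $1/2+\sqrt{\beta/2}$ fraction of
the inputs.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
Let $k=2+\lceil(2\log(2n/\eps^2))^C\rceil$. For a large enough $C''$ we have
\[
k+1+2\log(1/\eps)\le\log^{C''}(n/\eps)\le n.
\]
Let $f$ be the extractor of Theorem~\ref{thm:main} with $h=m=1$, entropy $k$ and error
$\eps^2/2$. For $X$ and $a$ as in Theorem~\ref{thm:gpt}, the bit $f(X)+f(X+a)$ is
$\eps^2/2$-close to uniform. So that theorem applies with $\beta=\eps^2$. Since
$\sqrt{\beta/2}<\eps$, we obtain
\[
\SROLBP_\eps(f)\ge\eps^22^{n-k-1}\ge2^{\,n-\log^{C''}(n/\eps)}.\qedhere
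\]
\end{proof}

\section{Open Problems}\label{sec:open}

A random function is a directional affine extractor for entropy $O(\log(n/\eps))$, whereas we
need $\poly(\log(n/\eps))$. A first step toward closing this gap would be error
$2^{-k/\polylog(n)}$. One obstacle is that Lemma~\ref{lem:bins} uses independence among about
$\log(1/\eps)$ rows, each of which reads more than $\log(1/\eps)$ bits. A second question is
whether a seed of low probabilistic degree can help for sumset sources or for two independent
sources. Our proof of Claim~\ref{clm:corr} needs the source to be affine. Finally, our error
is too large to improve the bounds of~\cite{LZ26} for weakly read-once linear branching
programs, and it would be interesting to prove size $2^{n-o(n)}$ in that model.

\begin{thebibliography}{CHLLTV26}\small

\bibitem[BCDT19]{BCDT19} A.~Ben-Aroya, G.~Cohen, D.~Doron, and A.~Ta-Shma. Two-source
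condensers with low error and small entropy gap via entropy-resilient functions.
\emph{RANDOM}, 2019.

\bibitem[Bou07]{Bou07} J.~Bourgain. On the construction of affine extractors.
\emph{Geometric and Functional Analysis}, 17(1), 2007.

\bibitem[CGL16]{CGL16} E.~Chattopadhyay, V.~Goyal, and X.~Li. Non-malleable extractors and
codes, with their many tampered extensions. \emph{STOC}, 2016.

\bibitem[CGL21]{CGL21} E.~Chattopadhyay, J.~Goodman, and J.-J.~Liao. Affine extractors for
almost logarithmic entropy. \emph{FOCS}, 2021.

\bibitem[CHLLTV26]{CHLLTV26} E.~Chattopadhyay, P.~Hatami, C.~H.~Lee, S.~Lovett, A.~Tal, and
E.~Viola. Exponential correlation bounds for polynomials. arXiv:2609.28839, 2026.

\bibitem[CL17]{CL17} E.~Chattopadhyay and X.~Li. Non-malleable codes and extractors for
small-depth circuits, and affine functions. \emph{STOC}, 2017.

\bibitem[CL23]{CL23} E.~Chattopadhyay and J.-J.~Liao. Hardness against linear branching
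programs and more. \emph{CCC}, 2023.

\bibitem[Coh15]{Coh15} G.~Cohen. Local correlation breakers and applications to three-source
extractors and mergers. \emph{FOCS}, 2015.

\bibitem[CZ19]{CZ19} E.~Chattopadhyay and D.~Zuckerman. Explicit two-source extractors and
resilient functions. \emph{Annals of Mathematics}, 189(3), 2019.

\bibitem[DF25]{DF25} D.~Doron and O.~Fridman. Bit-fixing extractors for almost-logarithmic
entropy. \emph{RANDOM}, 2025.

\bibitem[DW09]{DW09} Y.~Dodis and D.~Wichs. Non-malleable extractors and symmetric key
cryptography from weak secrets. \emph{STOC}, 2009.

\bibitem[Fei99]{Fei99} U.~Feige. Noncryptographic selection protocols. \emph{FOCS}, 1999.

\bibitem[FS12]{FS12} M.~Forbes and A.~Shpilka. On identity testing of tensors, low-rank
recovery and compressed sensing. \emph{STOC}, 2012.

\bibitem[GK16]{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs.
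\emph{Combinatorica}, 36(2), 2016.

\bibitem[GPT22]{GPT22} S.~Gryaznov, P.~Pudl\'ak, and N.~Talebanfard. Linear branching
programs and directional affine extractors. \emph{CCC}, 2022. arXiv:2201.10997.

\bibitem[GR08]{GR08} A.~Gabizon and R.~Raz. Deterministic extractors for affine sources over
large fields. \emph{Combinatorica}, 28(4), 2008.

\bibitem[GRS06]{GRS06} A.~Gabizon, R.~Raz, and R.~Shaltiel. Deterministic extractors for
bit-fixing sources by obtaining an independent seed. \emph{SIAM Journal on Computing}, 36(4),
2006.

\bibitem[KKL88]{KKL88} J.~Kahn, G.~Kalai, and N.~Linial. The influence of variables on
Boolean functions. \emph{FOCS}, 1988.

\bibitem[KS64]{KS64} W.~Kautz and R.~Singleton. Nonrandom binary superimposed codes.
\emph{IEEE Transactions on Information Theory}, 10(4), 1964.

\bibitem[KvMS12]{KvMS12} J.~Kinne, D.~van Melkebeek, and R.~Shaltiel. Pseudorandom
generators, typically-correct derandomization, and circuit lower bounds.
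\emph{Computational Complexity}, 21(1), 2012.

\bibitem[Li11]{Li11} X.~Li. A new approach to affine extractors and dispersers. \emph{CCC},
2011.

\bibitem[Li13]{Li13} X.~Li. New independent source extractors with exponential improvement.
\emph{STOC}, 2013.

\bibitem[Li16]{Li16} X.~Li. Improved two-source extractors, and affine extractors for
polylogarithmic entropy. \emph{FOCS}, 2016.

\bibitem[Li23]{Li23} X.~Li. Two source extractors for asymptotically optimal entropy, and
(many) more. \emph{FOCS}, 2023. arXiv:2303.06802.

\bibitem[LZ24a]{LZ24a} X.~Li and Y.~Zhong. Explicit directional affine extractors and
improved hardness for linear branching programs. \emph{CCC}, 2024. arXiv:2304.11495.

\bibitem[LZ24b]{LZ24b} X.~Li and Y.~Zhong. Two-source and affine non-malleable extractors for
small entropy. \emph{ICALP}, 2024. arXiv:2404.17013.

\bibitem[LZ26]{LZ26} X.~Li and Y.~Zhong. Non-malleable affine extractors with small error and
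complexity lower bounds. arXiv:2610.02407, 2026.

\bibitem[Rao09]{Rao09} A.~Rao. Extractors for low-weight affine sources. \emph{CCC}, 2009.

\bibitem[Raz87]{Raz87} A.~Razborov. Lower bounds on the size of bounded depth circuits over a
complete basis with logical addition. \emph{Mathematical Notes}, 41(4), 1987.

\bibitem[RRV02]{RRV02} R.~Raz, O.~Reingold, and S.~Vadhan. Extracting all the randomness and
reducing the error in Trevisan's extractors. \emph{Journal of Computer and System Sciences},
65(1), 2002.

\bibitem[Sha08]{Sha08} R.~Shaltiel. How to get more mileage from randomness extractors.
\emph{Random Structures \& Algorithms}, 33(2), 2008.

\bibitem[Smo87]{Smo87} R.~Smolensky. Algebraic methods in the theory of lower bounds for
Boolean circuit complexity. \emph{STOC}, 1987.

\bibitem[Tre01]{Tre01} L.~Trevisan. Extractors and pseudorandom generators. \emph{Journal of
the ACM}, 48(4), 2001.

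\bibitem[Yeh11]{Yeh11} A.~Yehudayoff. Affine extractors over prime fields.
\emph{Combinatorica}, 31(2), 2011.

\end{thebibliography}
\end{document}
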